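\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\dr}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Self-similarity of the Parisi solution at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pankov predicted that, as the temperature $T$ tends to zero, the Parisi solution of the Sherrington--Kirkpatrick model becomes self-similar near overlap one. We prove this for every external field. We also show that the entropy and one minus the Edwards--Anderson parameter are asymptotic to universal multiples of $T^2$, and we identify the slope at the origin of the density of local fields in the ground state. The proofs rest on monotonicity formulas derived from the martingale dual of the Parisi formula.
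\end{abstract}

\maketitle

\section{Introduction and main results}

Fix $h\ge0$, and let $(g_{ij})_{i<j}$ be independent standard Gaussians, with $g_{ji}:=g_{ij}$. The Sherrington--Kirkpatrick model assigns to $\si\in\{-1,1\}^N$ the energy and the local fields
\[
H_N(\si):=\frac1{\sqrt N}\sum_{i<j}g_{ij}\si_i\si_j+h\sum_i\si_i,
\qquad L_i(\si):=h+\frac1{\sqrt N}\sum_{j\ne i}g_{ij}\si_j .
\]
At temperature $T>0$, we set
\[
F(T):=\lim_{N\to\infty}\frac TN\,\E\log\sum_{\si}\exp(H_N(\si)/T).
\]
The function $F$ is convex. Its right derivative $S(T)$ is the entropy, and its limit $F(0)$ at zero is the ground state energy. Given a probability measure $\mu$ on $[0,1]$, put $\ga(t):=\mu[0,t]/T$ and let $\Phi$ solve
\begin{equation}\label{e.pde}
-\dr_t\Phi=\tfrac12\big(\dr_x^2\Phi+\ga(t)(\dr_x\Phi)^2\big),\qquad \Phi(1,x)=T\log(2\cosh(x/T)).
\end{equation}
According to the Parisi formula \cite{Guerra,Talagrand,Panchenko},
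\[
F(T)=\min_\mu\Big\{\Phi(0,h)-\frac12\int_0^1t\ga(t)\d t\Big\}.
\]
The minimizer $\mu_T$ is unique \cite{AC15}. Lopatto recently proved that, for every $T<1$, its support is an interval $[q_-,q_+]$, possibly a single point; see Theorem~1.1 in \cite{Lop1} for $h=0$ and in \cite{Lop2} for $h>0$. The number $q_+$ is the Edwards--Anderson parameter.

Thouless, Anderson and Palmer \cite{TAP} predicted in 1977 that $S(T)$ and $1-q_+$ are asymptotically proportional to $T^2$, and that the density of local fields at $T=0$ has a positive slope at the origin. These laws were studied within the Parisi solution in \cite{SD}. Pankov \cite{Pankov} explained them by a self-similar solution of the Parisi equations, which should describe the overlaps $q$ with $T^2\ll1-q\ll1$. He supported this by a numerical linear stability analysis and by numerical integration. The goal of this paper is to prove these predictions. The main difficulty is to exclude solutions that keep oscillating from one scale to the next.

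To describe the self-similar solution, consider the problem of finding $c\in\R$ and positive functions $a,w\in C^2(-1,1)$, tending to zero at $\pm1$, such that
\begin{equation}\label{e.ode}
a''+\frac1a+2c=0,\qquad a^2w''+2w=0,\qquad w'\in L^2,\qquad \int_{-1}^1w=\frac12 .
\end{equation}

\begin{theorem}[Pankov's scaling]\label{t.scaling}
Problem \eqref{e.ode} has exactly one solution $(c_*,a_*,w_*)$, and $c_*>0$. For every $h\ge0$,
\[
\frac{\sqrt\tau}{T}\,\mu_T[0,1-\tau]\longrightarrow c_*\qquad\text{as $\tau\to0$ and $\tau/T^2\to\infty$.}
\]
\end{theorem}

In particular, the zero-temperature order parameter of \cite{AC17}, which is the limit of $\mu_T[0,t]/T$, is asymptotic to $c_*(1-t)^{-1/2}$ as $t\to1$. The next result describes the window $1-q\asymp T^2$, which carries the mass of $\mu_T$.

\begin{theorem}[low-temperature laws]\label{t.laws}
There exist $\kappa_*\in[3/2,2]$, $s_*\ge\pi^2/6-1$, a number $\zeta_*$ and a probability measure $\nu_*$ on $[\kappa_*,\infty)$, none of which depends on $h$, such that for every $h\ge0$, as $T\to0$,
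\[
\frac{1-q_+}{T^2}\to\kappa_*,\qquad \frac{S(T)}{T^2}\to s_*,\qquad \mu_T(\{q_+\})\to\zeta_*,
\]
and the image of $\mu_T$ under $q\mapsto(1-q)/T^2$ converges weakly to $\nu_*$. Moreover, $\nu_*[\tau,\infty)\sim c_*\tau^{-1/2}$ as $\tau\to\infty$, and $F(T)=F(0)+s_*T^3/3+o(T^3)$.
\end{theorem}

The last result returns to the spin system. In a ground state, $2|L_i(\si)|$ is the cost of flipping the $i$-th spin.

\begin{theorem}[slope of the pseudogap]\label{t.gap}
For every $h\ge0$, there is a probability density $\varrho_h$ on $[0,\infty)$ with the following property. If $\si^N$ are random configurations such that $(\max H_N-H_N(\si^N))/N\to0$ in probability, then $\frac1N\sum_i\delta_{|L_i(\si^N)|}$ converges weakly in probability to $\varrho_h(x)\d x$. Furthermore,
\begin{equation}\label{e.slope}
\lim_{x\downarrow0}\frac{\varrho_h(x)}x=b_*:=\lim_{m\uparrow1}\frac{4w_*(m)}{a_*(m)\int_0^m a_*^{-1}}\in(0,\infty).
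\end{equation}
\end{theorem}

The numerical values found in \cite{Pankov}, which we neither use nor certify, are $c_*^2\approx0.4108$, $b_*/2\approx0.301$, $\kappa_*\approx1.592$, $s_*\approx0.721$ and $\zeta_*\approx0.44$. We obtain no rate of convergence. We also do not treat mixed $p$-spin models, because we use that the support of $\mu_T$ is connected.

The closest rigorous work is that of H.-B.~Chen \cite{HBChen}. For $h=0$, he proved that $T^2<1-q_+<2T^2$ and $\mu_T(\{q_+\})>1/3$. He also studied subsequential limits at the endpoint $q_+$, and left their uniqueness open. From \cite{HBChen} we borrow the moment formula for the atom at $q_+$ and the use of Chebyshev's association inequality. The monotonicity of the transformed density in Lemma~\ref{l.shape} appears in \cite{HBChen,Lop2}, and shape inequalities for $\Phi$ in the magnetization variable are central to \cite{Lop1}. Upper bounds on the zero-temperature order parameter near $1$ are given in \cite{HCKO}. Local fields under the Gibbs measure were studied in \cite{Chatterjee,WKChen} at high temperature, and in \cite{AJ} for generic models. To our knowledge, none of the limits defining $c_*$, $\kappa_*$, $s_*$, $\zeta_*$, $\nu_*$ and $b_*$ was known to exist.

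Our main tool is Mourrat's ``un-inverted'' Parisi formula \cite[Theorems~1 and~2]{Mourrat}. Let $W$ be a Brownian motion, and let $\eta(m):=-\sum_\pm\frac{1\pm m}2\log\frac{1\pm m}2$. In our normalization, the formula reads
\begin{equation}\label{e.uninv}
F(T)=\sup_\al\Big\{\E\big[\al_1(h+W_1)+T\eta(\al_1)\big]-\frac1{2T}\sup_{t\in[0,1]}\int_t^1(s-\E\al_s^2)\d s\Big\},
\end{equation}
where $\al$ ranges over martingales with values in $[-1,1]$. With $\mu=\mu_T$, the optimal martingale is $\al_t=\dr_x\Phi(t,X_t)$, where
\begin{equation}\label{e.X}
X_0=h,\qquad \mathrm dX_t=\ga(t)\dr_x\Phi(t,X_t)\d t+\mathrm dW_t .
\end{equation}
For this martingale, every point of the support of $\mu_T$ attains the inner supremum.

We zoom in on $(t,x)=(1,0)$ and show that the limit is unique. We describe each limit through the law of the martingale $\al$, so that the magnetization becomes the space variable, as in \cite{JSS}. The saddle-point structure behind \eqref{e.uninv} gives an inequality between any two limits, since each martingale is suboptimal against the order parameter of the other. This is analogous to the uniqueness argument of Lasry and Lions \cite{LL}. It does not suffice here, because the limits live on an infinite time interval and the boundary term grows. We therefore apply the inequality to a limit and its own infinitesimal dilation. It gives the sign of the one problematic term in the derivative of an entropy that measures the failure of self-similarity. A Hardy inequality then shows that this entropy either vanishes or grows faster than scaling allows. A second argument of the same type handles the window of size $T^2$. Finally, a variant of Guerra's interpolation relates the local fields to $X_1$.

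\section{Proofs}

\subsection{Estimates at positive temperature}
We take $T<1$ and $\mu=\mu_T$. Constants $C$, and those implicit in $\asymp$, may depend on $h$ but not on $T$. Write $m:=\dr_x\Phi$ and $\chi:=\dr_x^2\Phi$. The function $\Phi$ is even in $x$, its $x$-derivatives of positive order are bounded and continuous, $|m|<1$ and $\chi>0$; see \cite{AC15,JT}. The maximum principle on the half-line, applied to the odd function $\dr_x\chi$, shows that $\chi$ is nonincreasing in $|x|$. By It\^o's formula,
\begin{equation}\label{e.ito}
\mathrm dm(t,X_t)=\chi\d W_t,\qquad \mathrm d\chi(t,X_t)=\dr_x\chi\d W_t-\ga\chi^2\d t .
\end{equation}
The function maximized over $t$ in \eqref{e.uninv} has first derivative $\E\al_t^2-t$ and second derivative $\E\chi(t,X_t)^2-1$. The first derivative is nonnegative at $0$ and negative at $1$. Hence $q_+<1$, and
\begin{equation}\label{e.opt}
\E m(t,X_t)^2=t,\qquad \E\chi(t,X_t)^2\le1\qquad(t\in[q_-,q_+]),
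\end{equation}
with equality in the second relation if $q_-<q_+$. For $t\ge q_+$, we have $\ga=1/T$ and $m=\tanh(x/T)$. We denote by $p(t,\cdot)$ the even part of the density of $X_t$. It solves $\dr_tp=\frac12\dr_x^2p-\dr_x(\ga mp)$.

\begin{lemma}[shape estimates]\label{l.shape}
For $t\in(0,1]$ and $x\ge0$,
\begin{equation}\label{e.shape}
\chi\ge\ga(1-m^2),\qquad -\frac xt\le\dr_x\log p\le\ga m+\frac ht .
\end{equation}
Moreover, $\chi e^{\ga\Phi}/K$ is nonincreasing in $x\ge0$, where $K(t,x):=\E\sech((x+W_{1-t})/T)$.
\end{lemma}

\begin{proof}
Start $X$ from $x$ at time $t$. Since $\ga(t)\le\ga(s)\le1/T$ for $s\ge t$, \eqref{e.ito} gives
\[
\chi(t,x)=\E\Big[\frac{1-m(1,X_1)^2}T+\int_t^1\ga\chi^2\d s\Big]\ge\ga(t)(1-m(t,x)^2).
\]
This also holds at $t=0$.

Put $b:=\ga m$. The odd function $J:=t\dr_xp+xp$ satisfies
\[
\dr_tJ=\tfrac12\dr_x^2J-\dr_x(bJ)-J\dr_xb+p\,(b+x\dr_xb-t\dr_x^2b),
\]
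and the last term is nonnegative for $x\ge0$. If we mollify the initial law, then $J(0,x)=xp(0,x)$, and the maximum principle gives $J\ge0$ for $x\ge0$. So $pe^{x^2/2t}$ is nondecreasing in $x\ge0$, and this persists when the mollification is removed.

For the other two claims, let $B$ be a Brownian motion. By \eqref{e.pde}, we have $\mathrm d\Phi(s,B_s)=m\d B_s-\frac12\ga m^2\d s$. The Girsanov density of $X$ with respect to $B$ on $[t_1,t_2]$ is therefore
\[
\exp\Big(\ga(t_2)\Phi(t_2,B_{t_2})-\ga(t_1)\Phi(t_1,B_{t_1})-\int_{(t_1,t_2]}\Phi(s,B_s)\d\ga(s)\Big).
\]
Let $p^0(t,\cdot)$ be the even part of the density of $h+W_t$. By \eqref{e.ito}, the process $\chi(s,X_s)\exp\int_t^s\ga\chi$ is a martingale. We obtain, up to factors independent of $x$,
\begin{align*}
\frac{pe^{-\ga\Phi}}{p^0}(t,x)&\propto\E\Big[e^{-\int_{(0,t]}\Phi\d\ga}\ \Big|\ B_0=h,\ |B_t|=x\Big],\\
\frac{\chi e^{\ga\Phi}}K(t,x)&\propto\E\Big[\frac{\sech(B_1/T)}{K(t,x)}\,e^{\int_t^1\ga\chi\d s-\int_{(t,1]}\Phi\d\ga}\ \Big|\ B_t=x\Big].
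\end{align*}
Both exponentials are nonincreasing functionals of the path $|B|$. Consider $|B|$ run backwards in the first line, and under the tilted law in the second. In each case it is a continuous strong Markov process started from $x$, whose transition kernels do not depend on $x$. Merging two copies when they meet shows that its law is stochastically increasing in $x$. Both ratios are thus nonincreasing, and it remains to note that $\dr_x\log p^0\le h/t$.
\end{proof}

\begin{lemma}[orders of magnitude]\label{l.orders}
For $T$ small enough,
\[
\ga(t)\le C(1-t)^{-1/2},\qquad q_-\le1-1/C,\qquad T^2\le1-q_+\le CT^2 .
\]
\end{lemma}

\begin{proof}
It suffices to prove the first bound for $t\in[q_-,q_+]$. There, \eqref{e.opt} and \eqref{e.shape} give $\ga(1-t)\le\E\chi\le1$. We may thus assume that $t\ge1/2$ and $\ga=\ga(t)\ge\max(1,8h)$. By \eqref{e.shape}, we have $m\ge\tanh(\ga x)$ for $x\ge0$, and $p\asymp p(t,0)$ on $[0,1/\ga]$. For $x\ge1/\ga$, we get $m\ge1/2$ and
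\[
\dr_x\log\big(p(1-m^2)\big)\le-\ga m+2h\le-\ga/4 .
\]
Hence $1-t=\int p(1-m^2)\d x\le Cp(t,0)/\ga$. The Cauchy--Schwarz inequality gives $\int_0^{1/\ga}\chi^2\d x\ge\ga/4$, so $\E\chi^2\le1$ implies $p(t,0)\le C/\ga$. The first bound follows.

Suppose that $t=q_-\ge1/2$. Then $X_t=h+W_t$, so $p\ge1/C$ on $[-1,1]$. Thus $\int_{-1}^1\chi^2\le C$ and $|m|\le C\sqrt{|x|}$ on $[-1,1]$, whence $1-t=\int p(1-m^2)\ge1/C$.

Finally, $\ga(q_+)=1/T$ gives $1-q_+\le CT^2$. So $q_-<q_+$ for small $T$, and \eqref{e.opt} at $q_+$ reads
\begin{equation}\label{e.end}
\E\sech^2(X_{q_+}/T)=1-q_+,\qquad \E\sech^4(X_{q_+}/T)=T^2 .
\end{equation}
In particular $1-q_+\ge T^2$.
\end{proof}

\begin{lemma}[bounds at each scale]\label{l.scale}
There is $\tau_0>0$ such that, for $T$ small enough, $T^2\le\tau\le\tau_0$, $t=1-\tau$, $x\ge0$ and $j\ge1$,
\begin{gather}
|\dr_x^jm|\le C_j\tau^{-j/2},\qquad 1-m\le Ce^{-x/(2\sqrt\tau)},\qquad 1-m\le C\sqrt\tau\,\chi,\label{e.mbounds}\\
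p(t,0)\asymp\sqrt\tau,\qquad p(1-m^2)\le C\sqrt\tau\,e^{-x/(8\sqrt\tau)},\label{e.pbounds}\\
\P(|X_s|\le\sqrt\tau)\le C\tau,\qquad \P(|X_s|\le C\sqrt\tau)\ge\tau/C\qquad(t\le s\le1).\label{e.mass}
\end{gather}
\end{lemma}

\begin{proof}
The first bound is interior parabolic regularity for $-\dr_tm=\frac12\dr_x^2m+\ga m\dr_xm$, using $|m|\le1$ and Lemma~\ref{l.orders}. The function $K(t,\cdot)$ is proportional to the density of $W_\tau+T\xi$, where $\xi$ is independent with density $\sech/\pi$. It is even and log-concave. As $T\le\sqrt\tau$, Lemma~\ref{l.shape} gives, for $x,y\ge0$,
\[
\frac{\chi(t,x+y)}{\chi(t,x)}\le\frac{K(t,y)}{K(t,0)}\le Ce^{-y/(2\sqrt\tau)} .
\]
Multiplying by $\chi(t,x)$ and integrating in $x$ or in $y$ yields the rest of \eqref{e.mbounds}.

Take $\tau_0\le\min(1/2,1-q_-)$. By \eqref{e.shape}, we have $p\ge p(t,0)e^{-x^2}$ and $p\sqrt{1-m^2}\le p(t,0)e^{2hx}$. For small $\tau_0$, these bounds and \eqref{e.mbounds} give $p(1-m^2)\le Cp(t,0)e^{-x/(8\sqrt\tau)}$ and
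\[
A(\tau):=\int p(1-m^2)\d x\asymp p(t,0)\sqrt\tau .
\]
We have $A(\tau)=\tau$ for $\tau\ge1-q_+$. For smaller $\tau$, we have $0\le A'=\E\chi^2\le A/T^2$. By Lemma~\ref{l.orders}, $A\asymp\tau$ in both cases, which proves \eqref{e.pbounds}. Finally, \eqref{e.mass} follows from $|X_s-X_t|\le C\sqrt\tau+|W_s-W_t|$ and $C^{-1}\sqrt\tau e^{-x^2}\le p(t,x)\le C\sqrt\tau e^{Cx/\sqrt\tau}$.
\end{proof}

\subsection{Scaling limits}
For $\ep>0$, $\tau\in[0,\ep^{-2})$ and $t=1-\ep^2\tau$, set
\[
\ga^\ep(\tau):=\ep\ga(t),\qquad m^\ep(\tau,x):=m(t,\ep x),\qquad p^\ep(\tau,x):=\ep^{-1}p(t,\ep x).
\]
Consider a sequence $(T,\ep)\to(0,0)$ along which either $T/\ep$ equals a fixed $\theta>0$, or $T/\ep$ tends to $\theta=0$. Put $I:=\{\tau>0:\tau\ge\theta^2\}$. By the preceding lemmas, Helly's theorem and interior parabolic estimates, we can pass to a subsequence along which:
\begin{itemize}
\item $(1-q_+)/\ep^2$ converges to some $k\in[\theta^2,C\theta^2]$;
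\item $\ga^\ep$ converges at every continuity point of its nonincreasing limit;
\item $m^\ep$, $p^\ep$ and their $x$-derivatives converge locally uniformly on $I\times\R$.
\end{itemize}
We call the result a \emph{scaling limit at temperature $\theta$}, whatever the value of $h$ it comes from. Until Subsection~\ref{ss.end}, the letters $\ga,m,p$ and $\chi=\dr_xm$ refer to such a limit. Statements involving $\ga(\tau)$ or a $\tau$-derivative are meant at continuity points of $\ga$.

\begin{lemma}[properties of scaling limits]\label{l.limits}
A scaling limit satisfies $0\le\ga\le C\tau^{-1/2}$, $|m|<1$, the bounds \eqref{e.mbounds}, and
\begin{equation}\label{e.system}
\dr_\tau m=\tfrac12\dr_x^2m+\ga m\dr_xm,\qquad -\dr_\tau p=\tfrac12\dr_x^2p-\dr_x(\ga mp).
\end{equation}
For $\tau\in I$ and $x\ge0$,
\begin{equation}\label{e.limshape}
\dr_x\chi\le0,\qquad 0\le\dr_x\log p\le\ga m,\qquad p\asymp\sqrt\tau+x .
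\end{equation}
The function $A(\tau):=\int p(1-m^2)\d x$ satisfies
\begin{equation}\label{e.A}
A(\tau)=\tau\quad(\tau\ge k),\qquad \int_\tau^k(A(s)-s)\d s\ge0\quad(\theta^2\le\tau\le k).
\end{equation}
If $\theta>0$, then $\ga=1/\theta$ for $\tau<k$ and $m=\tanh(x/\theta)$ for $\tau\le k$. If $\theta=0$, then
\begin{equation}\label{e.gauss}
-\dr_x\log\chi\ge\ga m+x/\tau\qquad(x\ge0).
\end{equation}
\end{lemma}

\begin{proof}
The equations and non-strict inequalities pass to the limit, and $|m|<1$ follows from the strong maximum principle. The relations \eqref{e.A} come from \eqref{e.opt} and the optimality of $q_+$ in \eqref{e.uninv}, with \eqref{e.pbounds} providing domination. By \eqref{e.mass}, for $R\ge\sqrt\tau$ we have $\int_0^Rp\d x\le CR^2$ and $\int_0^{CR}p\d x\ge R^2/C$. Since $p$ is nondecreasing in $x\ge0$ and $p(\tau,0)\asymp\sqrt\tau$, we get $p\asymp\sqrt\tau+x$. If $\theta=0$, then the rescaled and normalized function $K$ of Lemma~\ref{l.shape} tends to $e^{-x^2/2\tau}$, which gives \eqref{e.gauss}.
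\end{proof}

We now take $m\in(-1,1)$ as the space variable. A subscript $\tau$ denotes a derivative at fixed $m$, and $g_x=\chi g_m$. Integrals with no indicated measure are taken with respect to $\mathrm dm$ over $(-1,1)$. The rescaled, symmetrized law of the optimal martingale has density $\rho:=p/\chi$. We define
\[
w(\tau,m):=\int_{|m|}^1\!\int_0^{y}\rho(\tau,y')\d y'\d y,\qquad f:=\chi p,\qquad u:=-2\tau\chi_\tau/\chi,
\]
so that $w_{mm}=-\rho$, $w(\tau,\pm1)=0$ and $2\int w=A$. Replacing $\ep$ by $\sqrt\lambda\ep$ produces a scaling limit at temperature $\theta/\sqrt\lambda$, the \emph{dilation} by $\lambda$. For this limit,
\begin{equation}\label{e.dilation}
(\ga^\lambda,\chi^\lambda,p^\lambda,w^\lambda)(\tau,m)=(\lambda^{1/2}\ga,\lambda^{1/2}\chi,\lambda^{-1/2}p,\lambda^{-1}w)(\lambda\tau,m).
\end{equation}

Call a function $g$ \emph{tame} if, for all $j\ge0$ and $\delta>0$, the function $(1-m^2)^\delta\dr_x^jg$ is bounded in $m$, locally uniformly in $\tau\in I$. Tame functions are integrable and form an algebra. The next lemma thus justifies our differentiations under the integral sign. The boundary terms in our integrations by parts are $1-m^2$ times a tame function, so they vanish.

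\begin{lemma}[equations in the martingale variable]\label{l.dual}
The functions $p$, $\chi/(1-m^2)$, $w/(1-m^2)$, their reciprocals, their $\tau$-derivatives, and $w_m$ are tame. At $\tau=1$ and for fixed $h$, the bounds are uniform over scaling limits with $\theta\le1$. We have
\begin{equation}\label{e.dual}
(1/\chi)_\tau=-\tfrac12\chi_{mm}-\ga,\qquad w_\tau=\tfrac12f=-\tfrac12\chi^2w_{mm},\qquad p_\tau=\ga\chi p-\tfrac12(\chi^2p_m)_m .
\end{equation}
Let $\cL g:=g_\tau+\frac12\chi^2g_{mm}+\chi^2(f_m/f)g_m$. If $g$ is locally Lipschitz in $\tau$, and $g$ and $g_\tau$ are tame, then
\begin{gather}
(fg)_\tau+\tfrac12\chi^2(fg)_{mm}=f\,(\cL g-ug/\tau),\label{e.conj}\\
\frac{\mathrm d}{\mathrm d\tau}\int pg=\int p\,(\cL g+\ga\chi g).\label{e.evol}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{e.mbounds}, $x$ is tame and $(1-m^2)/\chi$ is bounded. By \eqref{e.limshape} and interior estimates, $1/p$ is bounded and the $x$-derivatives of $p$ grow at most linearly. For $x\ge0$, we interpolate on $[x,x+1]$ between the supremum of $1-m$, attained at $x$, and the bound on $\dr_x^nm$. This gives $|\dr_x^jm|\le C(1-m)^{1-j/n}$ for $1\le j<n$, so $\chi/(1-m^2)$ is tame. Since $w_m=-\int_0^xp\d x'$ is tame, so is $w/(1-m^2)$. By concavity, $w\ge(1-|m|)w(\tau,0)\ge(1-|m|)A/4$. The reciprocals are therefore tame. All these bounds depend only on the constants in Lemma~\ref{l.limits}.

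By \eqref{e.system}, $x_\tau=-\frac12\chi_m-\ga m$. Since $x_m=1/\chi$, the first equation in \eqref{e.dual} follows. Next,
\[
-(w_m)_\tau=-\tfrac12p_x+\ga mp+p\,x_\tau=-\tfrac12f_m .
\]
Both $w$ and $f$ vanish at $\pm1$, so $w_\tau=f/2$. Also $\rho_\tau=-\frac12f_{mm}$, and $p=\chi\rho$ yields the third equation. These equations show that the $\tau$-derivatives are tame. From $f=\chi^2\rho$ we get $f_\tau+\frac12\chi^2f_{mm}=-uf/\tau$, hence \eqref{e.conj}. Finally, two integrations by parts give
\[
\int p\,(\cL g-g_\tau)=\frac12\int\chi^2p_mg_m=-\frac12\int(\chi^2p_m)_m\,g,
\]
and \eqref{e.evol} follows from the equation for $p$.
\end{proof}

\subsection{Two inequalities}
The next lemma is the form taken by the saddle-point inequalities of \cite{Mourrat} in the scaling limit. Up to a term that cancels, $\int w_i/\chi_j$ is the value function of the martingale problem for $\ga_j$, integrated against the law of the $i$-th martingale.

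\begin{lemma}[duality inequality]\label{l.duality}
For two scaling limits at the same temperature $\theta$, indexed by $1$ and $2$, let
\[
D:=-\int\Big(\frac1{\chi_1}-\frac1{\chi_2}\Big)(w_1-w_2),\qquad \cE:=\frac12\int(p_1+p_2)\frac{(\chi_1-\chi_2)^2}{\chi_1\chi_2}.
\]
For $\tau>\max(k_1,k_2)$, we have $D'(\tau)=\cE(\tau)$ and $D(\tau)\ge\int_{\theta^2}^\tau\cE(s)\d s\ge0$.
\end{lemma}

\begin{proof}
By \eqref{e.dual} and integration by parts,
\[
\frac{\mathrm d}{\mathrm d\tau}\int\frac{w_i}{\chi_j}=\int\rho_i\Big(\chi_i+\frac{(\chi_i-\chi_j)^2}{2\chi_j}\Big)-\frac12\ga_jA_i .
\]
Hence $D'=\cE+\frac12(\ga_1-\ga_2)(A_1-A_2)$. If $\theta=0$, then $A_1=A_2$. Moreover, $|D|\le C\tau^{3/2}$ by \eqref{e.dilation} and Lemma~\ref{l.dual}, so $D$ tends to zero with $\tau$ and the claim follows.

If $\theta>0$, then $\chi_1=\chi_2$ at $\tau=\theta^2$, so $D(\theta^2)=0$. We have
\[
\int_{\theta^2}^\tau(\ga_1-\ga_2)(A_1-s)\d s=\int_{\theta^2}^{k_1}(\theta^{-1}-\ga_2)(A_1-s)\d s .
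\]
This is nonnegative by \eqref{e.A}, since $\theta^{-1}-\ga_2$ is nonnegative and nondecreasing. Adding the same inequality with the indices exchanged concludes the proof.
\end{proof}

\begin{lemma}[Hardy inequality]\label{l.hardy}
Let $L\ge2$, and let $\mathrm d\omega=e^{-U}\mathrm dx$ on $[0,\infty)$, where $U\in C^1$ and $U'(x)\ge\frac{19}{20}\min(x,L)$. Let $\Psi$ be convex and $C^1$, with $0<\Psi(y)\le\beta y^2$ for $y\ne0$. Suppose that $\ph\in C^1$ satisfies $\int\Psi'(\ph)\,r\d\omega=0$ for some positive nonincreasing function $r$. Then
\begin{equation}\label{e.hardy}
\int\Psi(\ph)\d\omega\le\frac{10}7\,\beta\int\ph'^2\d\omega .
\end{equation}
If $\Psi(y)=y^2$, we also have, for an absolute constant $C$,
\begin{equation}\label{e.tail}
\int_L^\infty\ph^2\d\omega\le\frac CL\int\ph'^2\d\omega .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be locally Lipschitz with $\psi(0)=0$, and let $b(x):=1/\min(x,2)$. Expand $\int_0^R(\psi'-b\psi)^2\d\omega\ge0$ and integrate by parts. The boundary term at $R$ has a favorable sign, and letting $R\to\infty$ gives
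\begin{equation}\label{e.hardy0}
\int\psi'^2\d\omega\ge\int(bU'-b'-b^2)\psi^2\d\omega\ge\frac7{20}\int\max\big(2,\min(x,L)\big)\psi^2\d\omega .
\end{equation}
This proves \eqref{e.hardy} if $\ph(0)=0$. Otherwise, we may assume by symmetry that $\ph(0)>0$. We may also assume that $\ph'\in L^2(\omega)$, so that $\ph\in L^2(\omega)$.

Since $\Psi'(y)$ has the sign of $y$, the function $\ph$ has a first zero $x_0$. Put $\ph_2:=\max(\ph,0)\mathbf 1_{x>x_0}$ and $\ph_1:=\ph-\ph_2$. The function $\Psi'(\ph_1)$ is positive before $x_0$ and nonpositive afterwards. Therefore
\[
r(x_0)\int\Psi'(\ph_1)\d\omega\le\int\Psi'(\ph_1)r\d\omega=-\int\Psi'(\ph_2)r\d\omega\le0 .
\]
By convexity, $\int\Psi(\ph_1)\d\omega\le\int\Psi(\ph_1-\ph(0))\d\omega$. We have $\Psi(\ph)=\Psi(\ph_1)+\Psi(\ph_2)$, and $\ph'^2=\ph_1'^2+\ph_2'^2$ almost everywhere. Applying \eqref{e.hardy0} to $\ph_1-\ph(0)$ and to $\ph_2$ gives \eqref{e.hardy}.

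If $\Psi(y)=y^2$, then \eqref{e.hardy} and \eqref{e.hardy0} give $\ph(0)^2\omega[0,\infty)\le6\int\ph'^2\d\omega$. Since $\omega[L,\infty)\le Ce^{-L/2}\omega[0,1]$, the bound \eqref{e.tail} follows from \eqref{e.hardy0} with $\psi=\ph-\ph(0)$.
\end{proof}

We will apply this lemma to even functions, with $\mathrm d\omega=p\d m=p\chi\d x$ and $r=\chi$, in the variable $x/\sqrt\tau$. By \eqref{e.limshape}, the assumption on $U$ holds as soon as
\begin{equation}\label{e.convex}
-\chi_m-\ga m\ge\frac{19}{20\,\tau}\min(x,L\sqrt\tau)\qquad(x\ge0).
\end{equation}

\subsection{Uniqueness of the scaling limits}

\begin{proposition}[rigidity at temperature zero]\label{p.zero}
Problem \eqref{e.ode} has a unique solution, and $c_*>0$. The only scaling limit at temperature $0$ is given by
\[
\ga=\frac{c_*}{\sqrt\tau},\qquad \chi=\frac{a_*(m)}{\sqrt\tau},\qquad p=2\sqrt\tau\,\frac{w_*(m)}{a_*(m)},\qquad x=\sqrt\tau\int_0^m\frac1{a_*}.
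\]
\end{proposition}

\begin{proof}
Fix a scaling limit at temperature $0$, and set
\[
G:=\frac{w}{\tau w_\tau}=\frac{2w}{\tau f},\qquad \mathcal H(\tau):=\int p\,(G-1-\log G)\ge0 .
\]
We will show that $\mathcal H$ vanishes.

\emph{Step 1.} We claim that
\begin{equation}\label{e.three}
\int f(G-1)=0,\qquad G\le2,\qquad \int p\,(u-1)(G-1)\ge0 .
\end{equation}
The first integral equals $A/\tau-A'=0$.

For the second claim, fix $\tau$ and put $Z(x):=\exp(\ga\int_0^xm\d x')$ and $R:=\tau\chi-(1-m)x$. By \eqref{e.gauss}, $ZR$ tends to zero at infinity, and for $x\ge0$,
\[
(ZR)_x/Z=\tau(\chi_x+\ga m\chi)+x\chi-(1-m)(1+\ga mx)\le-(1-m).
\]
Hence $\int_x^\infty(1-m)Z\d x'\le ZR$. Since $p$ is nondecreasing and $p/Z$ is nonincreasing, Fubini's theorem gives
\[
w=(1-m)\int_0^xp\d x'+\int_x^\infty(1-m)p\d x'\le p\big((1-m)x+R\big)=\tau f .
\]

For the third claim, apply Lemma~\ref{l.duality} to the scaling limit and its dilation by $\lambda$. At $\lambda=1$,
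\[
\dr_\lambda(1/\chi^\lambda)=\frac{u-1}{2\chi},\qquad \dr_\lambda w^\lambda=\frac{\tau f}2(1-G).
\]
Divide the inequality $D\ge0$ by $(\lambda-1)^2$ and let $\lambda\to1$. Dominated convergence applies by Lemma~\ref{l.dual}, and yields the claim.

\emph{Step 2.} We have $w=f\tau G/2$ and $w_\tau+\frac12\chi^2w_{mm}=0$, so \eqref{e.conj} gives $\cL G=(u-1)G/\tau$. By \eqref{e.evol} and the chain rule,
\begin{equation}\label{e.mono}
\mathcal H'=\frac1\tau\int p\,(u-1)(G-1)+\frac12\int p\,(\log G)_x^2+\ga\int f\,(G-1-\log G).
\end{equation}
The first and third terms are nonnegative. Let $\Psi(y):=e^y-1-y$ for $y\le\log2$, and $\Psi(y):=y+1-2\log2$ for $y\ge\log2$. This function is convex and $C^1$. The ratio $\Psi(y)/y^2$ is at most $(1-\log2)/(\log2)^2<0.64$ on the first range, and at most $1/(8\log2-4)<0.65$ on the second.

By \eqref{e.gauss} and \eqref{e.three}, Lemma~\ref{l.hardy} applies to $\ph=\log G$ with $\beta=2/3$. It gives $\mathcal H\le\frac{20}{21}\tau\int p(\log G)_x^2$, and so
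\[
\tau\mathcal H'\ge\tfrac{21}{40}\,\mathcal H .
\]
On the other hand, \eqref{e.dilation} and Lemma~\ref{l.dual} give $\mathcal H\le C\tau^{1/2}$ for all $\tau$. Thus $\tau^{-21/40}\mathcal H$ is nonnegative, nondecreasing, and tends to zero at infinity. It vanishes identically.

\emph{Step 3.} We have shown that $G=1$, that is, $w=\tau w_*(m)$ for some $w_*$. By \eqref{e.dual}, $\chi=\tau^{-1/2}a_*(m)$ and $\ga=c_*\tau^{-1/2}$, where $(c_*,a_*,w_*)$ solves \eqref{e.ode}. The identity $\int a_*w_*''=\int a_*''w_*$ gives $c_*=\int w_*/a_*>0$.

It remains to compare two solutions of \eqref{e.ode}, with $c_1\le c_2$. At a positive maximum of $a_1-a_2$ we would have $(a_1-a_2)''>0$. Hence $a_1\le a_2$, and
\[
(w_1'w_2-w_1w_2')'=2w_1w_2(a_2^{-2}-a_1^{-2})\le0 .
\]
Concavity gives $|w_i'|\le w_i/(1-|m|)$, and $w_i'\in L^2$ gives $w_i=o(\sqrt{1-|m|})$. The Wronskian thus tends to zero at both ends, and so it is zero. It follows that $a_1=a_2$, $c_1=c_2$ and $w_1=w_2$.
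\end{proof}

\begin{proposition}[uniqueness at temperature one]\label{p.one}
There is only one scaling limit $(\ga,m,p,k)$ at temperature $1$, and it satisfies $\sqrt\tau\ga(\tau)\to c_*$ as $\tau\to\infty$.
\end{proposition}

\begin{proof}
Consider two such limits. By a diagonal argument and Proposition~\ref{p.zero}, their dilations by $\lambda$ converge as $\lambda\to\infty$ to the self-similar limit, locally uniformly with all $x$-derivatives. In particular $\sqrt\tau\ga_i(\tau)\to c_*$. As $\ga_i$ is nonincreasing and at most $1$, there is $\Lambda\ge1$ with $\Lambda^{-1}\le\ga_1/\ga_2\le\Lambda$.

\emph{Step 1.} We show that, uniformly on $[1,\infty)\times(-1,1)$,
\begin{equation}\label{e.compar}
u_i\ge0,\qquad \chi_1\asymp\chi_2,\qquad p_1\asymp p_2 .
\end{equation}
We use a comparison principle for $\mathcal P\chi:=(1/\chi)_\tau+\frac12\chi_{mm}$. Suppose that $\chi$ and $\bar\chi$ obey the bounds of Lemma~\ref{l.dual}, that $\mathcal P\chi\ge\mathcal P\bar\chi$, and that $\chi\le\bar\chi$ at $\tau=1$. With $v:=\chi-\bar\chi$, integrating by parts on each component of $\{v>0\}$ gives, for almost every $\tau$,
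\[
\frac{\mathrm d}{\mathrm d\tau}\int(1-m^2)\Big(\frac1{\bar\chi}-\frac1\chi\Big)_+\le\frac12\int_{\{v>0\}}(1-m^2)v_{mm}\le-\int v_+\le0 .
\]
Hence $\chi\le\bar\chi$ for all $\tau\ge1$.

Recall that $\mathcal P\chi_i=-\ga_i\ge-1$ and $\chi_i(1,m)=1-m^2$. Taking $\bar\chi=1-m^2$ gives $\chi_i\le1-m^2$. Since $\ga_i$ is nonincreasing, we can then compare $\chi_i(\cdot+s,\cdot)$ with $\chi_i$ for $s>0$. This shows that $\chi_i$ is nonincreasing in $\tau$, that is, $u_i\ge0$. Consequently $\mathcal P(\Lambda\chi_2)\le\Lambda\mathcal P\chi_2\le\mathcal P\chi_1$, so $\chi_1\le\Lambda\chi_2$. Likewise $\chi_2\le\Lambda\chi_1$. The functions $x_i=\int_0^m\chi_i^{-1}$ are therefore comparable, and so are $p_1$ and $p_2$ by \eqref{e.limshape}.

\emph{Step 2.} We drop the index $2$ from the notation and set
\[
g:=\frac{w_1-w}f,\qquad \mathcal N:=\int pg^2,\qquad Q:=\int pg_x^2 .
\]
For $\tau\ge\max(k_1,k_2)$, we have $\int fg=(A_1-A_2)/2=0$.

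Fix $L\ge2$. For large $\tau$, the bound \eqref{e.convex} holds on $[0,L\sqrt\tau]$. Indeed, its left side vanishes at $x=0$ and, after dilation, converges in $C^1$ to that of a limit satisfying \eqref{e.gauss}. Moreover, $u\ge0$ means that $\chi_{mm}\le-2\ga$. The left side of \eqref{e.convex} is thus nondecreasing, and \eqref{e.convex} holds for all $x\ge0$. By Lemma~\ref{l.hardy}, for $\tau$ large enough in terms of $L$,
\begin{equation}\label{e.NQ}
\mathcal N\le\frac{10}7\tau Q,\qquad \int_{\{|x|\ge L\sqrt\tau\}}pg^2\le\frac CL\,\tau Q .
\end{equation}

\emph{Step 3.} Put
\[
e:=1-\frac\chi{\chi_1},\qquad \delta:=\frac{p_1(\chi_1+\chi)}{2p\chi}-1 .
\]
In the notation of Lemma~\ref{l.duality}, we have $D=\int peg$, and $\int pe^2\le C\cE$ by \eqref{e.compar}. By \eqref{e.dual},
\[
(fg)_\tau+\tfrac12\chi^2(fg)_{mm}=\tfrac12\rho_1(\chi_1^2-\chi^2)=fe(1+\delta).
\]
So \eqref{e.conj} gives $\cL g=ug/\tau+e(1+\delta)$. Applying \eqref{e.evol} to $g^2$, we obtain
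\begin{equation}\label{e.mono2}
\mathcal N'\ge Q+\frac2\tau\,\mathcal N+2D-\frac2\tau\int p(1-u)_+g^2+2\int p\,\delta eg .
\end{equation}
The functions $(1-u)_+$ and $\delta$ are bounded, by \eqref{e.compar}. For each $L$, they tend to zero uniformly on $\{|x|\le L\sqrt\tau\}$ as $\tau\to\infty$. This follows from the convergence of the dilations, since $u=-\tau\chi(\chi_{mm}+2\ga)$ equals $1$ for the self-similar limit. By \eqref{e.NQ}, we deduce that
\[
\int p\big((1-u)_++\delta^2\big)g^2\le o(1)\,\tau Q .
\]
By the Cauchy--Schwarz inequality and $D'=\cE$, the last two terms in \eqref{e.mono2} are at most $o(1)(Q+\tau D')$ in absolute value. Using \eqref{e.NQ} again, we get for large $\tau$ that
\[
\mathcal N'\ge\frac{13}{5\tau}\,\mathcal N+2D-\tau D' .
\]
Since $D\ge0$, the nonnegative function $M:=\mathcal N+\tau D$ satisfies $\tau M'\ge\frac{13}5M$ for large $\tau$. But $M\le C\tau^{5/2}$ by \eqref{e.dilation} and Lemma~\ref{l.dual}. Hence $M=0$ for large $\tau$.

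\emph{Step 4.} Since $D=0$ for large $\tau$, Lemma~\ref{l.duality} gives $\chi_1=\chi_2$ for all $\tau\ge1$. Then $\ga_1=\ga_2$ by \eqref{e.dual}. Since $\mathcal N=0$, we have $p_1=p_2$ for large $\tau$. This extends to all $\tau\ge1$, by uniqueness for the second equation in \eqref{e.system} among functions of linear growth.

Suppose finally that $k_1<k_2$. On $(k_1,k_2)$ we would have $A(\tau)=\tau$, $\ga=1$ and $\chi=1-m^2$. By \eqref{e.dual},
\[
0=A''=\int\chi p_\tau=2\int p\,(1-m^2)(1-3m^2).
\]
On this interval, $p\sqrt{1-m^2}$ is nonincreasing in $|m|$ by \eqref{e.limshape}. Since $\int\sqrt{1-m^2}\,(1-3m^2)=\pi/8$, Chebyshev's association inequality shows that the right side is positive. This contradiction proves that $k_1=k_2$.
\end{proof}

\subsection{Back to the spin system}\label{ss.end}
The letters $\ga,\Phi,m,\chi,p,X$ again refer to the model at temperature $T$. One more lemma is needed, to connect $X_1$ with the local fields.

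\begin{lemma}[interpolation with local fields]\label{l.guerra}
For every $\ph\in C_c^\infty(\R)$ there is $C$ such that, for $T<1$ and $|\delta|\le1$,
\[
\limsup_{N\to\infty}\frac1N\E\max_\si\Big\{H_N(\si)+\delta\sum_i\ph(L_i(\si))\Big\}\le F(T)+\delta\,\E\ph(X_1)+\frac{C\delta^2}T .
\]
\end{lemma}

\begin{proof}
We adapt Guerra's interpolation \cite{Guerra}, as presented in \cite[Chapters~2 and~3]{Panchenko}. Let $\mu$ first be finitely supported, with atoms at $0$ and $1$. Let $(v_a)$ be the associated Ruelle cascade, with overlap $q(a,a')$, so that $q(a,a)=1$. Let $Z_i(a)$ and $Y(a)$ be independent centered Gaussian fields with covariances $q$ and $q^2/2$, built from independent standard Gaussians $z$ and $y$ on the tree. For $s\in[0,1]$, set
\begin{align*}
L_i^s&:=h+\sqrt s\,(L_i(\si)-h)+\sqrt{1-s}\,Z_i(a),\\
V&:=\sqrt{\frac sN}\sum_{i<j}g_{ij}\si_i\si_j+\sqrt{sN}\,Y(a)+\sum_i\Big(\si_i\big(h+\sqrt{1-s}\,Z_i(a)\big)+\delta\ph(L_i^s)\Big),
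\end{align*}
and $\psi(s):=\frac TN\E\log\sum_{\si,a}v_ae^{V/T}$. We view $V$ as a function of $(\sqrt s\,g,\sqrt s\,y,\sqrt{1-s}\,z)$ and differentiate in these variables. Write $\langle\cdot\rangle$ for the Gibbs average, with superscripts for replicas. Gaussian integration by parts gives
\[
\psi'(s)=\frac1{2N}\E\Big\langle\Delta_gV-\Delta_zV+\frac{\mathcal K^{11}-\mathcal K^{12}}T\Big\rangle,
\]
where $\mathcal K^{12}:=\nabla_gV^1\cdot\nabla_gV^2+\nabla_yV^1\cdot\nabla_yV^2-\nabla_zV^1\cdot\nabla_zV^2$.

We have $\Delta_gV-\Delta_zV=-\frac\delta N\sum_i\ph''(L_i^s)=O(1)$. Put $\hat\si_i:=\si_i+\delta\ph'(L_i^s)$ and $R:=\hat\si^1\cdot\hat\si^2/N$. Then $\dr_{g_{ij}}V=N^{-1/2}(\hat\si_i\hat\si_j+O(\delta^2))$, while the other two terms of $\mathcal K^{12}$ are $Nq^2/2$ and $-NqR$. Therefore
\[
\mathcal K^{12}/N=\tfrac12(R-q)^2+O(\delta^2+N^{-1}).
\]
For two equal replicas, $q=1$ and $R=1+O(\delta)$. It follows that $\psi'\le C(\delta^2+N^{-1})/T$.

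By the standard cascade identities, the field $Y$ contributes $\frac12\int_0^1t\ga(t)\d t$ to $\psi(1)$, and $\psi(0)=\Phi^\delta(0,h)$. Here $\Phi^\delta$ solves \eqref{e.pde} with $\delta\ph$ added to the terminal condition. The upper limit in the statement is thus at most
\[
\Phi^\delta(0,h)-\frac12\int_0^1t\ga(t)\d t+C\delta^2/T .
\]
By continuity in $\mu$, this bound holds for $\mu=\mu_T$. The difference $\Psi:=\Phi^\delta-\Phi$ solves
\[
-\dr_t\Psi=\tfrac12\dr_x^2\Psi+\ga m\dr_x\Psi+\tfrac12\ga(\dr_x\Psi)^2 .
\]
As $\ga\le1/T$, the process $e^{\Psi(t,X_t)/T}$ is a submartingale. Hoeffding's lemma then gives
\[
\Psi(0,h)\le T\log\E e^{\delta\ph(X_1)/T}\le\delta\,\E\ph(X_1)+C\delta^2/T. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.scaling}]
Take $\ep=\sqrt\tau$. The quantity in the statement is $\ga^\ep(1)$, which tends to $c_*$ by Proposition~\ref{p.zero}.
\end{proof}

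\begin{proof}[Proof of Theorem~\ref{t.laws}]
Take $\ep=T$. By Proposition~\ref{p.one}, the rescaled objects converge as $T\to0$, and the limit does not depend on $h$. In particular, $(1-q_+)/T^2$ converges to $\kappa_*:=k$. Since $\mu_T[0,1-T^2\tau]=\ga^\ep(\tau)\le C\tau^{-1/2}$, the statements about $\nu_*$ follow as well.

Let $P(x)$ be the limit density at time $\kappa_*$. By \eqref{e.shape} and \eqref{e.pbounds}, we have $p(q_+,Tx)\le CTe^{(1+2hT)|x|}$. So for continuous even $\ph$ with $|\ph|\le Ce^{-3|x|/2}$,
\begin{equation}\label{e.endlaw}
T^{-2}\,\E\ph(X_{q_+}/T)\to\int_\R\ph P\d x .
\end{equation}
On $(q_-,q_+)$ we have $\E\chi^2=1$, so \eqref{e.ito} gives $\E(\dr_x\chi)^2=2\ga\E\chi^3$ almost everywhere. Letting $t\uparrow q_+$, we find as in \cite{HBChen} that
\[
\mu_T(\{q_+\})=3-\frac{2\,\E\sech^4(X_{q_+}/T)}{\E\sech^6(X_{q_+}/T)}.
\]
This converges by \eqref{e.endlaw}.

We turn to the entropy. Let $\al$ be optimal at temperature $T$. As a function of the temperature, the functional in \eqref{e.uninv} evaluated at $\al$ lies below $F$ and touches it at $T$. If $F$ is differentiable at $T$, then
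\[
S(T)=\E\eta(\al_1)+\frac1{2T^2}\int_{q_+}^1(s-\E\al_s^2)\d s=\E\eta(\al_{q_+})-\frac{(1-q_+)^2}{4T^2}.
\]
The second equality is It\^o's formula, with $\eta''=-1/(1-m^2)$ and $\mathrm d\al=T^{-1}(1-\al^2)\d W$ on $[q_+,1]$. The function $S$ is right-continuous, and $F$ is differentiable outside a countable set. Thus \eqref{e.endlaw} gives
\[
\frac{S(T)}{T^2}\to s_*:=\int_\R\eta(\tanh x)P(x)\d x-\frac{\kappa_*^2}4 .
\]
Integrating in $T$ yields the expansion of $F$.

Finally, \eqref{e.end} gives $\int P\sech^2\d x=\kappa_*$ and $\int P\sech^4\d x=1$. On $[0,\infty)$, the function $P$ is nondecreasing and $P/\cosh$ is nonincreasing. By Chebyshev's association inequality, the ratio of these two integrals lies between its values for $P=1$ and $P=\cosh$, which are $3/2$ and $2$. Similarly, the expansion $\eta(m)=\sum_{n\ge1}\frac{1-m^{2n}}{2n(2n-1)}$ shows that $\eta(m)/(1-m^2)$ increases with $|m|$. Since $\int_\R\eta(\tanh x)\d x=\pi^2/6$, we get $s_*\ge\pi^2\kappa_*/12-\kappa_*^2/4\ge\pi^2/6-1$.
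\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.gap}]
Write $X_1^T$ for $X_1$ at temperature $T$, and fix $\ph\in C_c^\infty(\R)$. The maximum in Lemma~\ref{l.guerra} is a $C\sqrt N$-Lipschitz function of $g$, so its variance is $O(N)$. Also $H_N(\si^N)/N\to F(0)$ in probability. We evaluate the maximum at $\si^N$, choose $\delta=\pm T^2$, and use $F(T)-F(0)\le CT^3$. For each small $T$, with probability tending to one as $N\to\infty$,
\[
\Big|\frac1N\sum_i\ph(L_i(\si^N))-\E\ph(X_1^T)\Big|\le CT .
\]
It follows that $\E\ph(X_1^T)$ is Cauchy as $T\to0$. The variables $X_1^T$ are tight by Lemma~\ref{l.orders}. They therefore converge in law, and the empirical measure of the local fields has the same limit.

By \eqref{e.shape}, the density of $|X_1^T|$ multiplied by $e^{x^2/2}$ is nondecreasing. These densities are thus locally bounded, uniformly in $T$. By Helly's theorem, the limit law of $|X_1^T|$ has a density $\varrho_h$ such that $\varrho_h(x)e^{x^2/2}$ is nondecreasing.

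Now let $\ep\to0$ and $T/\ep\to0$, and let $p_*(\tau,x)=\sqrt\tau\,p_*(1,x/\sqrt\tau)$ be the density in Proposition~\ref{p.zero}. The equation for $p^\ep$, Lemma~\ref{l.orders} and \eqref{e.mass} give, for $\tau\le1$,
\[
\Big|\int_\R\ph(x)\big(p^\ep(0,x)-p^\ep(\tau,x)\big)\d x\Big|\le C_\ph\int_0^\tau(1+\ga^\ep)\d s\le C_\ph\sqrt\tau .
\]
We pass to the limit first in $(T,\ep)$ and then as $\tau\to0$. This shows that $p^\ep(0,x)\d x$ and $p_*(\tau,x)\d x$ converge vaguely to the same even measure. By self-similarity, this measure gives $[-R,R]$ a mass proportional to $R^2$, so it equals $\frac b2|x|\d x$ for some $b$. By \eqref{e.limshape}, $b\in(0,\infty)$. Since $p_*(\tau,\cdot)$ is monotone on $[0,\infty)$, it converges pointwise on $(0,\infty)$. Hence $b=2\lim_{x\to\infty}p_*(1,x)/x$, which is the constant $b_*$ in \eqref{e.slope}.

We have shown that $\ep^{-2}\P(|X_1^T|\le\ep)\to b_*/2$ whenever $\ep\to0$ and $T/\ep\to0$. Choosing $T$ small enough in terms of $\ep$ gives $\int_0^\ep\varrho_h\sim b_*\ep^2/2$. As $\varrho_h(x)e^{x^2/2}$ is monotone, this implies $\varrho_h(x)\sim b_*x$.
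\end{proof}

\end{document}
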